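\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\oo}{\mathfrak{o}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Free Quotients of $SL_2$ over Finitely Generated Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $R$ be an affine algebra of dimension $\geq 2$ over a field which is not algebraic over a finite field, or a finitely generated algebra of dimension $\geq 3$ over $\mathbb{Z}$ or over an arbitrary field. We construct a homomorphism from $SL_2(R)$ onto a free group of infinite rank which kills all unipotent matrices. In particular, $SL_2(R)$ is neither elementary nor finitely generated. For every finitely generated domain of dimension $\geq 3$, we answer a question of Rapinchuk and Abramenko in the negative. We also prove that the automorphism group of the affine plane over a domain $D \supset \mathbb{Q}$ is generated by affine and exponential automorphisms only if $D$ is a field.
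\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the problem of deciding for which finitely generated commutative algebras $R$ the group $SL_2(R)$ is generated by elementary matrices, by unipotent matrices or by finitely many matrices. Write $E_n(R)$ for the subgroup of $SL_n(R)$ generated by elementary matrices and $U_2(R)$ for the subgroup of $SL_2(R)$ generated by all unipotent matrices. The group $U_2(R)$ is normal and contains $E_2(R)$.

If $k$ is a field, the Euclidean algorithm gives $SL_2(k[x]) = E_2(k[x])$, and Suslin proved that $SL_n = E_n$ over all polynomial and Laurent polynomial rings over $k$ when $n \geq 3$ (cf. \cite{Su}). In contrast, Cohn found a matrix in $SL_2(k[x,y])$ which is not elementary (cf. \cite{C}). His matrix is unipotent. Grunewald, Mennicke and Vaserstein later showed that unipotent matrices do not generate $SL_2(\mathbb{Z}[x])$, nor $SL_2(k[x,y])$ for finite $k$ (cf. \cite{GMV}). Krsti\'c and McCool then proved that $SL_2(D[y])/U_2(D[y])$ has a free quotient of infinite rank for every domain $D$ which is not a field (cf. \cite{KM}). Up to normalization, they used matrices of the form
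\[
C(x,y) = \begin{pmatrix} 1+xy+x^2y^2 & x^3 \\ -y^3 & 1-xy \end{pmatrix}.
\]

These results rely on a polynomial variable, and the problem becomes harder as elements are inverted. Bachmuth and Mochizuki proved that $SL_2 \neq E_2$ for Laurent polynomial rings in at least two variables over $\mathbb{Z}$ and in at least three variables over a field (cf. \cite{BM}). Non-elementary matrices over Laurent polynomial rings in two variables over fields have been found only recently (cf. \cite{IS}, \cite{NE}); the second of these papers also treats rings of the form $R[1/\pi]$. Following a question of Rapinchuk, Abramenko asked whether $SL_2(R)$ is at least contained in a finitely generated subgroup of $SL_2(K)$ when $R$ is a finitely generated domain with fraction field $K$. He gave a negative answer for $R = R_0[s,t]$, where $R_0$ has infinitely many non-associated prime elements (cf. \cite{Ab}).

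We show that no special shape of $R$ is needed: a lower bound on the dimension is enough. Our tool is a homomorphism $\rho$ from $GL_2(O[1/z])$ to the free group on symbols $[\mathfrak{a}]$, where $z$ is a prime element of a Noetherian domain $O$ and $\mathfrak{a}$ runs through the proper ideals of $O$. We first establish its basic properties (Proposition \ref{P:kernel} and Theorem \ref{T:value} in the text):

\medskip\noindent
\textbf{Theorem 1.} The homomorphism $\rho$ kills all unipotent and all diagonal matrices. If $z,u,v$ is a regular sequence in $O$ and $\alpha+\beta \geq 1$, then
\[
\rho\big(C(uz^{-\alpha}, vz^{-\beta})\big) = [(z,u^2,v)]\,[(z,u,v^2)]^{-1} \neq 1.
\]

A finitely generated algebra can be mapped to a ring $O[1/z]$ in two ways. One can let $z$ be the equation of a divisor at infinity, or one can let $z$ be a uniformizer for a valuation on the ground field. This leads to our main result (Theorems \ref{T:dim2} and \ref{T:dim3} in the text):

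\medskip\noindent
\textbf{Theorem 2.} Assume that $R$ is one of the following:
\begin{itemize}
\item[a)] a finitely generated algebra of dimension $\geq 2$ over a field which is not algebraic over a finite field;
\item[b)] a finitely generated algebra of dimension $\geq 3$ over $\mathbb{Z}$ or over any field.
\end{itemize}
Then $SL_2(R)/U_2(R)$ has a free quotient of infinite rank. In particular, $SL_2(R)$ is not generated by the unipotent matrices together with finitely many conjugacy classes.

\medskip
Thus $SL_2(R) \neq E_2(R)$ for the coordinate ring of every complex affine variety of dimension $\geq 2$, however many units it has. The bound in a) is optimal, as the ring $k[x]$ shows. The bound in b) is optimal over $\mathbb{Z}$ by the equality $SL_2(\mathbb{Z}[t,t^{-1}]) = E_2(\mathbb{Z}[t,t^{-1}])$, which is due to Abramenko and Bux and is cited as forthcoming in \cite{NE}. We do not decide which two-dimensional algebras over $\mathbb{Z}$, or over algebraic extensions of finite fields, satisfy $SL_2 = E_2$.

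The proof of b) also settles the question of Rapinchuk and Abramenko in all dimensions $\geq 3$ (Theorem \ref{T:Rap} in the text):

\medskip\noindent
\textbf{Theorem 3.} Let $R$ be a domain of dimension $\geq 3$ which is finitely generated over $\mathbb{Z}$, and let $K$ be its fraction field. Then no finitely generated subgroup of $GL_2(K)$ contains $SL_2(R)$.

\medskip
Generation by unipotent matrices has a non-linear counterpart. The exponential generators conjecture predicts that polynomial automorphisms in characteristic $0$ are composites of affine automorphisms and exponentials of locally nilpotent derivations (cf. \cite[\S 2.1]{vdE}). Nagata's automorphism of $D[x,y]$, which is not tame over $D$ when the domain $D$ is not a field (cf. \cite{Na}), is such an exponential. We decide the question in two variables over all domains containing $\mathbb{Q}$ (Theorem \ref{T:exp} in the text):

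\medskip\noindent
\textbf{Theorem 4.} Let $D$ be a domain which contains $\mathbb{Q}$ and is not a field. Then $\Aut_D(D[x,y])$ maps onto a free group of infinite rank by a homomorphism which kills all affine and all exponential automorphisms.

\medskip
For $D = \mathbb{C}[z]$, this applies to the group of automorphisms of $\mathbb{C}[x,y,z]$ which fix $z$. It does not decide the conjecture for the full group $\Aut_{\mathbb{C}}(\mathbb{C}[x,y,z])$, where the factors are allowed to move $z$.

Trees have long been used in this subject. The $z$-adic tree and the associated amalgam appear in \cite{BM} and \cite{Ab}, and the free quotients in \cite{KM} come from Nagao's amalgam. What we add is an invariant labelling of the $z$-adic tree by Fitting ideals, which is defined for any ring $O[1/z]$ and is compatible with ramified extensions of the ground field.

Section \ref{S:trees} collects the facts on trees which we need. In Section \ref{S:Fitting}, we define $\rho$, evaluate it on $C(x,y)$ and study its behaviour under extension of scalars. Theorems 2, 3 and 4 are deduced in Section \ref{S:main}.

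\subsection*{Notation and Conventions}

Rings are commutative and have a unit, and dimension means Krull dimension. Prime elements are non-zero, and a regular sequence is required to generate a proper ideal. A matrix $g$ is unipotent if $g-1$ is nilpotent. Matrices act on column vectors, which we write as rows to save space.

\section{Preliminaries on trees}\label{S:trees}

Here we explain how an invariant labelling of the edges of a tree produces a group homomorphism. We then describe the two trees to which this will be applied. The material is standard (cf. \cite{Se}).

\subsection{Labelled trees}\label{SS:labels}

Let a group $G$ act on a tree, possibly with inversions, and let $\FF$ be a group. A labelling assigns an element $\lambda(p,q) \in \FF$ to each ordered pair of adjacent vertices in such a way that $\lambda(q,p) = \lambda(p,q)^{-1}$. It is invariant if $\lambda(gp,gq) = \lambda(p,q)$ for all $g \in G$.

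By a walk we mean a finite sequence of vertices in which consecutive terms are equal or adjacent. Put $\lambda(p,p) = 1$. For arbitrary vertices $p$ and $q$, let $\lambda(p,q)$ be the ordered product of the labels along a walk from $p$ to $q$. Every such walk reduces to the geodesic by removing repetitions and backtracks, so the product does not depend on the walk.

\begin{Lem}\label{L:hom}
Let $\lambda$ be an invariant labelling and let $o$ be a vertex. Then $\rho(g) = \lambda(o,go)$ defines a homomorphism $\rho: G \rightarrow \FF$. It kills every element which fixes a vertex.
\end{Lem}

\begin{proof}
We have $\rho(gh) = \lambda(o,go)\lambda(go,gho) = \rho(g)\rho(h)$. If $gp = p$, then $\rho(g) = \lambda(o,p)\lambda(gp,go) = \lambda(o,p)\lambda(p,o) = 1$.
\end{proof}

\begin{Lem}\label{L:rank}
Let $H$ be a subgroup of the free group on a set of letters. If infinitely many letters occur in the reduced words of elements of $H$, then $H$ is free of infinite rank.
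\end{Lem}

\begin{proof}
The group $H$ is free by the Nielsen--Schreier theorem, and a finitely generated subgroup involves only finitely many letters.
\end{proof}

\subsection{The tree of a discrete valuation}

Let $\oo$ be a discrete valuation ring with uniformizer $z$ and fraction field $K$. The homothety classes of $\oo$-lattices in $K^2$ are the vertices of a tree on which $GL_2(K)$ acts (cf. \cite[Chapter II, \S 1.1]{Se}). Two vertices are equal or adjacent if and only if they have representatives with $L \subset L' \subset z^{-1}L$. We often denote a vertex by a lattice representing it.

A unipotent element of $GL_2(K)$ is conjugate to a matrix in $GL_2(\oo)$, namely its Jordan form. Hence it fixes a vertex.

\subsection{The tree of the affine plane}\label{SS:Jung}

Let $K$ be a field. Consider the graph whose vertices are the $K$-subspaces $\langle 1,f \rangle$ and $\langle 1,f,g \rangle$ of $K[x,y]$, where $K[f,g] = K[x,y]$, and whose edges are the strict inclusions. By the theorem of Jung and van der Kulk, $\Aut_K(K[x,y])$ is the amalgamated product of its affine and triangular subgroups over their intersection (cf. \cite[Chapter 5]{vdE}). The graph above is the tree of this amalgam.

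If $K$ has characteristic $0$, then Rentschler's theorem says that any locally nilpotent $K$-derivation $\partial$ of $K[x,y]$ kills some $f$ as above (cf. \cite{Re}). Hence $\exp(\partial)$ fixes the vertex $\langle 1,f \rangle$.

\section{The Fitting homomorphism}\label{S:Fitting}

We now construct the homomorphism $\rho$ from the introduction and prove Theorem 1. Afterwards we extend $\rho$ to a ring of power series over an algebraically closed valued field.

\subsection{Definition and first properties}

Let $O$ be a Noetherian domain with fraction field $K$ and let $z \in O$ be a prime element. Put $B = O[1/z]$, $\overline{O} = O/zO$ and $\oo = O_{(z)}$. Then $\oo$ is a discrete valuation ring and $\oo \cap B = O$. For an $\oo$-lattice $L \subset K^2$, we set
\[
M(L) = L \cap B^2, \qquad \Phi(L) = \operatorname{Fitt}_2 M(L) \subset O.
\]
The $O$-module $M(L)$ lies between $z^N O^2$ and $z^{-N} O^2$ for large $N$. It is therefore finitely generated, so its Fitting ideal is defined. Moreover, $M(L)[1/z] = B^2$ and $\oo M(L) = L$. We have $\Phi(L) = O$ if and only if $M(L)$ is projective.

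Clearly $M(zL) = zM(L)$, and $M(gL) = gM(L)$ for $g \in GL_2(B)$. Thus $\Phi$ is a $GL_2(B)$-invariant function on the vertices of the tree of $\oo$.

\begin{Def}
Let $\FF(O)$ be the free group on symbols $[\mathfrak{a}]$, one for each proper ideal $\mathfrak{a}$ of $O$. For adjacent vertices $L$ and $L'$, put
\[
\lambda(L,L') =
\begin{cases}
[\Phi(L')] & \text{if } \Phi(L) = O \text{ and } \Phi(L') \neq O,\\
[\Phi(L)]^{-1} & \text{if } \Phi(L) \neq O \text{ and } \Phi(L') = O,\\
1 & \text{otherwise.}
\end{cases}
\]
The Fitting homomorphism $\rho: GL_2(B) \rightarrow \FF(O)$ is the homomorphism attached by Lemma \ref{L:hom} to this labelling and the vertex $\oo^2$.
\end{Def}

\begin{Prop}\label{P:kernel}
The homomorphism $\rho$ kills all unipotent and all diagonal matrices in $GL_2(B)$.
\end{Prop}

\begin{proof}
Unipotent matrices, scalar matrices and elements of $GL_2(O)$ fix vertices. Since $z$ is prime, $B^{\times} = O^{\times} z^{\mathbb{Z}}$, so only $\diag(1,z)$ remains to be considered. This matrix moves $\oo^2$ to an adjacent vertex with $\Phi = O$, and the label of the corresponding edge is $1$.
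\end{proof}

The next lemma computes $\Phi$ from generators and relations:

\begin{Lem}\label{L:pres}
Let $a_1,\dots,a_{r+2}$ generate the $B$-module $B^2$ and let $L = \sum_i \oo a_i$. Let $A$ be an $(r+2) \times r$-matrix over $O$ whose columns are relations among the $a_i$, and let $I$ be the ideal of its $r \times r$-minors. Assume the following:
\begin{itemize}
\item The ideal $I$ contains a power of $z$.
\item The map $\overline{O}^{\,r} \rightarrow \overline{O}^{\,r+2}$ given by $A$ is injective with torsion-free cokernel.
\end{itemize}
Then $\Phi(L) = I$.
\end{Lem}

\begin{proof}
Let $N$ be the cokernel of $A$ over $O$. By the first assumption, $N[1/z]$ is projective of rank $2$, so its surjection onto $B^2$ is an isomorphism. If $zw = Aw'$, then the injectivity of $A$ modulo $z$ shows that $z$ divides $w'$, and so $w$ is in the image of $A$. Hence $z$ is a non-zero-divisor on $N$, and $N$ is isomorphic to $M = \sum_i O a_i$.

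It remains to see that the inclusion $M \subset M(L)$ is an equality. Let $w \in M(L)$. There is $s \in O \setminus zO$ with $sw \in M$, and there is a least $j \geq 0$ with $z^j w \in M$. If $j > 0$, then $s z^j w \in zM$. As $M/zM$ is torsion-free over $\overline{O}$, this gives $z^j w \in zM$, contradicting the choice of $j$. Hence $M(L) \cong N$, and $\operatorname{Fitt}_2 N = I$.
\end{proof}

To check the second assumption, we will use the following consequence of the exactness of the Koszul complex: if $p,q$ is a regular sequence in $\overline{O}$, then $\overline{O}^{\,2}/\overline{O}(p,q)$ is isomorphic to the ideal generated by $p$ and $q$, and is therefore torsion-free.

\subsection{The value on $C(x,y)$}

The determinant of $C(x,y)$ is $(1-x^3y^3) + x^3y^3 = 1$, so this matrix lies in $SL_2$ of any ring containing $x$ and $y$.

\begin{Thm}\label{T:value}
Let $z,u,v$ be a regular sequence in $O$, and let $\alpha,\beta$ be integers with $\alpha+\beta \geq 1$. For $x = uz^{-\alpha}$ and $y = vz^{-\beta}$, we have
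\[
\rho(C(x,y)) = [(z,u^2,v)]\,[(z,u,v^2)]^{-1} \neq 1.
\]
\end{Thm}

\begin{proof}
Conjugation by $\diag(z^{3\alpha},1)$ transforms $C(x,y)$ into $C(z^{\alpha}x, z^{-\alpha}y)$. By Proposition \ref{P:kernel}, we may therefore assume that $x = u$ and $y = vz^{-m}$ with $m \geq 1$. We will write down a walk from $\oo^2$ to $C\oo^2$, where $C = C(x,y)$, and compute $\Phi$ along it.

Consider the following vectors in $B^2$:
\begin{align*}
w_0 &= (1,0), & w_1 &= (-x-x^2y,\; y^2), & b &= (0,1),\\
w_2 &= (x^2,-y), & w_3 &= (x^3,\; 1-xy), & c &= (1+xy+x^2y^2,\; -y^3).
\end{align*}
The columns of $C$ are $c$ and $w_3$. Direct substitution gives
\begin{align}
xw_0 + w_1 + yw_2 &= 0, & xw_1 + w_2 + yw_3 &= 0, \label{E:1}\\
b &= w_3 - xw_2, & c &= w_0 - yw_1, \label{E:2}\\
w_2 &= x^2w_0 - yb, & w_1 &= y^2w_3 - xc. \label{E:3}
\end{align}
For $0 \leq j \leq m$, define lattices by their generators over $\oo$:
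\begin{align*}
P_j &= \langle w_0,\; z^{-m}b,\; z^{-j}w_2 \rangle,\\
Q_j &= \langle w_0,\; z^{-j}w_1,\; z^{-m}w_2,\; z^{-m-j}w_3 \rangle,\\
P'_j &= \langle c,\; z^{-2m}w_3,\; z^{-j}w_1 \rangle.
\end{align*}
Each of these lists generates $B^2$ over $B$. Within each family, consecutive lattices satisfy $L \subset L' \subset z^{-1}L$.

By (\ref{E:3}), the last generators of $P_0$ and $P'_0$ are redundant. Hence
\[
P_0 = \diag(1,z^{-m})\,\oo^2, \qquad P'_0 = C\diag(1,z^{-2m})\,\oo^2.
\]
By (\ref{E:1}), the second generator of $Q_0$ and the third generator of $Q_m$ are redundant. It then follows from (\ref{E:2}) that $Q_0 = P_m$ and $Q_m = P'_m$. We obtain a walk
\[
\oo^2, \dots, P_0, P_1, \dots, P_m = Q_0, \dots, Q_m = P'_m, \dots, P'_1, P'_0, \dots, C\oo^2.
\]
Its initial part consists of the lattices $\diag(1,z^{-i})\oo^2$ with $0 \leq i \leq m$, and its final part consists of the lattices $C\diag(1,z^{-i})\oo^2$ with $2m \geq i \geq 0$. On both parts $\Phi = O$.

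Let $1 \leq j \leq m$. By (\ref{E:3}), the vectors $(u^2,-v,-z^j)$ and $(u,-v^2,z^j)$ are relations among the given generators of $P_j$ and $P'_j$ respectively. Both $u^2,v$ and $u,v^2$ are regular sequences in $\overline{O}$. So Lemma \ref{L:pres} applies and gives
\[
\Phi(P_j) = (z^j,u^2,v), \qquad \Phi(P'_j) = (z^j,u,v^2).
\]

Now let $0 < j < m$. By (\ref{E:1}), the columns of
\[
A = \begin{pmatrix} u & 0 \\ z^j & u \\ v & z^{m-j} \\ 0 & v \end{pmatrix}
\]
are relations among the given generators of $Q_j$. The ideal of $2 \times 2$-minors of $A$ contains $u^2$, $v^2$ and $z^m - uv$, and hence $z^{2m}$. Modulo $z$, the matrix $A$ is injective and its cokernel is the direct sum of two copies of $\overline{O}^{\,2}/\overline{O}(u,v)$. Lemma \ref{L:pres} shows that $\Phi(Q_j) \subset (z,u,v) \neq O$.

Consequently, the only steps of the walk with a non-trivial label are the one from $P_0$ to $P_1$ and the one from $P'_1$ to $P'_0$. This proves the formula.

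Finally, suppose that the two ideals are equal. Then $u = ru^2 + sv$ for some $r,s \in \overline{O}$. Since $v$ is a non-zero-divisor modulo $u$, we have $s = us'$, and so $1 = ru + s'v$ in $\overline{O}$. This contradicts $(z,u,v) \neq O$.
\end{proof}

\subsection{Extension of scalars}\label{SS:scalars}

Let $F$ be a complete discretely valued field with valuation ring $V$, uniformizer $\pi$ and residue field $\kappa$. Fix an algebraic closure $\overline{F}$, with residue field $\overline{\kappa}$. For a finite extension $F' \subset \overline{F}$, denote the corresponding objects by $V'$, $\pi'$ and $\kappa'$. We consider the domain
\[
B_{\infty} = \bigcup_{F'} V'[[u,v]][1/\pi] \subset \overline{F}[[u,v]],
\]
which contains $\overline{F}[u,v]$.

The construction above applies to the prime element $\pi'$ of $V'[[u,v]]$. We compose the Fitting homomorphism with $[\mathfrak{a}] \mapsto [\mathfrak{a}\,\overline{\kappa}[[u,v]]]$ and obtain
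\[
\rho_{F'}: GL_2\big(V'[[u,v]][1/\pi]\big) \rightarrow \FF(\overline{\kappa}[[u,v]]).
\]

\begin{Prop}\label{P:scalars}
The maps $\rho_{F'}$ are the restrictions of a single homomorphism $\rho_{\infty}: GL_2(B_{\infty}) \rightarrow \FF(\overline{\kappa}[[u,v]])$. It kills all unipotent and all diagonal matrices.
\end{Prop}

\begin{proof}
Since $F$ may be replaced by a finite extension, it is enough to show that $\rho_{F'}$ restricts to $\rho_F$. The second statement then follows from Proposition \ref{P:kernel}.

Put $O = V[[u,v]]$ and $O' = V'[[u,v]]$, and define $B,\oo$ and $B',\oo'$ accordingly. As $F$ is complete, $V'$ is a finite free $V$-module. Thus $O' = V' \otimes_V O$ and $B' = V' \otimes_V B$. Moreover, $\oo' = V' \otimes_V \oo$, because $\pi'O'$ is the only prime of $O'$ over $\pi O$. Let $e$ be the ramification index of $F'/F$.

An edge of the tree of $\oo$ is given by lattices $L_0 = \oo a \oplus \oo b$ and $L_1 = \oo a \oplus \oo \pi b$. In the tree of $\oo'$, the vertices $\oo' L_0$ and $\oo' L_1$ are joined by the walk
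\[
L'_i = \oo' a \oplus \oo' (\pi')^i b, \qquad 0 \leq i \leq e.
\]
We have to show that the product of the labels along this walk and the label $\lambda(L_0,L_1)$ have the same image in $\FF(\overline{\kappa}[[u,v]])$.

Fix $i$. Since $\pi V' \subset (\pi')^i V' \subset V'$, there are a $V$-basis $(\theta_j)$ of $V'$ and exponents $\varepsilon_j \in \{0,1\}$ with $(\pi')^i V' = \bigoplus_j V\pi^{\varepsilon_j}\theta_j$. Both exponents occur if $0 < i < e$. We get $L'_i = \bigoplus_j \theta_j L_{\varepsilon_j}$, and intersecting with $(B')^2 = \bigoplus_j \theta_j B^2$ gives
\[
M(L'_i) = \bigoplus_j \theta_j M(L_{\varepsilon_j})
\]
as $O$-modules. The rings $O \subset O'$ are regular local of dimension $3$. By the Auslander--Buchsbaum formula, a finite $O'$-module is therefore free over $O'$ if and only if it is free over $O$. Call a vertex $L$ free if $M(L)$ is free. We have shown that $L'_0$ is free if and only if $L_0$ is, that $L'_e$ is free if and only if $L_1$ is, and that an intermediate vertex is free if and only if both $L_0$ and $L_1$ are.

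If both or neither of $L_0$ and $L_1$ are free, all the labels in question are $1$. Otherwise we may assume by symmetry that only $L_0$ is free, and then the only non-trivial label on the walk is $[\Phi(L'_1)]$. After applying an element of $GL_2(B)$, we have $L_0 = \oo^2$. The line $L_1/\pi L_0$ is spanned by the reduction of a vector $(p,q) \in O^2$ whose entries are coprime in the factorial ring $\kappa[[u,v]]$. They remain coprime in the finite flat extension $\kappa'[[u,v]]$. We have
\[
L_1 = \oo\,(p,q) + \pi\oo^2, \qquad L'_1 = \oo'(p,q) + \pi'(\oo')^2.
\]
Lemma \ref{L:pres}, applied to the relations $(\pi,-p,-q)$ and $(\pi',-p,-q)$, gives $\Phi(L_1) = (\pi,p,q)$ and $\Phi(L'_1) = (\pi',p,q)$. These ideals have the same extension to $\overline{\kappa}[[u,v]]$.
\end{proof}

\section{Main results}\label{S:main}

We are now ready to prove Theorems 2, 3 and 4. For the first two, the task is to map the given algebra to one of the rings of Section \ref{S:Fitting} in such a way that its image contains elements $x,y$ as in Theorem \ref{T:value}. For the last one, we label the tree of the affine plane instead.

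\subsection{Algebras of dimension at least two over a field}

Let $k$ be a field which is not algebraic over a finite field. Then $k$ is algebraic over a purely transcendental extension $k_0$ of its prime field, and $k_0$ has a discrete valuation. In characteristic $0$, we take the Gauss extension of the $2$-adic valuation. In positive characteristic, we take the $t$-adic valuation for a member $t$ of the transcendence basis.

Let $\pi \in k_0$ be a uniformizer and let $F$ be the completion of $k_0$. We fix a $k_0$-embedding of an algebraic closure $\overline{k}$ into $\overline{F}$. The ring $B_{\infty}$ of Section \ref{SS:scalars} is then a $\overline{k}$-algebra.

\begin{Lem}\label{L:disc}
Let $R$ be a domain of dimension $2$ which is finitely generated over $k$. Then there are an integer $q \geq 1$ and a $k$-algebra homomorphism $R \rightarrow B_{\infty}$ whose image contains $u^q$ and $v^q$.
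\end{Lem}

\begin{proof}
Choose a Noether normalization $k[x_0,y_0] \subset R$ and generators $r_1,\dots,r_l$ of $R$. We work in an algebraic closure of the fraction field of $R$, which we take to contain $\overline{k}$. For a suitable power $q$ of the characteristic exponent, all $r_i^q$ are separable over $k(x_0,y_0)$. Hence all $r_i$ are separable over $\overline{k}(s,t)$, where $s = x_0^{1/q}$ and $t = y_0^{1/q}$. Their minimal polynomials $P_i(s,t,T)$ are monic in $T$, have coefficients in $\overline{k}[s,t]$ and have non-zero discriminants. Since $k$ is infinite, we may translate $x_0$ and $y_0$ by elements of $k$ so that no discriminant vanishes at $s=t=0$.

Let $F'/F$ be a finite extension containing the coefficients of all $P_i$ and the roots of all $P_i(0,0,T)$. Let $\theta$ be a root of $P_i(0,0,T)$ and put $d = (\partial P_i/\partial T)(0,0,\theta) \neq 0$. By Taylor expansion, for all large $N$ the polynomial
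\[
d^{-1}\pi^{-N} P_i(\pi^{2N}u,\; \pi^{2N}v,\; \theta + \pi^N T)
\]
lies in $V'[u,v][T]$ and is congruent to $T$ modulo $\pi$. It vanishes at $u=v=T=0$. By Hensel's lemma, it has a root in $V'[[u,v]]$ with constant term $0$. Thus $P_i(\pi^{2N}u,\pi^{2N}v,T)$ has a root in $B_{\infty}$ with constant term $\theta$. Choosing one $N$ for all $i$ and $\theta$, we see that these polynomials split into linear factors over $B_{\infty}$.

Now embed $\overline{k}(s,t)$ into the fraction field of $B_{\infty}$ by $s \mapsto \pi^{2N}u$ and $t \mapsto \pi^{2N}v$. This embedding extends to the splitting field of the $P_i$, and it sends each $r_i$ into $B_{\infty}$. Hence it maps $R$ into $B_{\infty}$. The elements $\pi^{-2Nq}x_0$ and $\pi^{-2Nq}y_0$ of $R$ are sent to $u^q$ and $v^q$.
\end{proof}

\begin{Thm}\label{T:dim2}
Let $k$ be a field which is not algebraic over a finite field, and let $R$ be a finitely generated $k$-algebra of dimension $\geq 2$. Then there is a homomorphism from $GL_2(R)$ to a free group which kills all unipotent and all diagonal matrices, and under which the image of $SL_2(R)$ is free of infinite rank.
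\end{Thm}

\begin{proof}
The ring $R$ has a quotient which is a domain of dimension $2$. By Lemma \ref{L:disc}, and because $\pi \in k^{\times}$, there are a homomorphism $R \rightarrow B_{\infty}$ and elements $x,y \in R$ with images $u^q/\pi$ and $v^q$. Compose the induced map on $GL_2$ with the homomorphism $\rho_{\infty}$ of Proposition \ref{P:scalars}. The composite kills unipotent and diagonal matrices.

For $n \geq 1$, apply Theorem \ref{T:value} to the regular sequence $\pi,u^{nq},v^q$ in $V[[u,v]]$. It shows that $C(x^n,y) \in SL_2(R)$ is sent to
\[
[(u^{2nq},v^q)]\,[(u^{nq},v^{2q})]^{-1}.
\]
The ideals of $\overline{\kappa}[[u,v]]$ occurring here are pairwise distinct. We conclude by Lemma \ref{L:rank}.
\end{proof}

For Laurent polynomial rings, the construction gives an explicit matrix:

\begin{Cor}
If $k$ has characteristic $0$, then $C\big(\frac{s-1}{2},\,t-1\big)$ is not a product of unipotent and diagonal matrices over $k[s^{\pm 1},t^{\pm 1}]$.
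\end{Cor}

\begin{proof}
Take $\pi = 2$, map $s$ and $t$ to the units $1+u$ and $1+v$ of $B_{\infty}$, and apply $\rho_{\infty}$. The image of the matrix is $[(u^2,v)][(u,v^2)]^{-1} \neq 1$.
\end{proof}

\subsection{Algebras of dimension at least three}

Over $\mathbb{Z}$ or over a finite field, there is no constant which can play the role of $\pi^{-1}$. We use a divisor at infinity instead.

\begin{Lem}\label{L:infinity}
Let $\Lambda$ be $\mathbb{Z}$ or a field, let $R$ be a domain of dimension $\geq 3$ which is finitely generated over $\Lambda$, and let $0 \neq f \in R$. Then there are a regular local ring $O$ with a regular system of parameters $z,u,v$ and an integer $\alpha \geq 1$ such that
\[
R[1/f] \subset O[1/z] \qquad \text{and} \qquad uz^{-\alpha},\; vz^{-\alpha} \in R.
\]
\end{Lem}

\begin{proof}
The normalization $\tilde{R}$ is finite over $R$, so there is $0 \neq c \in R$ with $c\tilde{R} \subset R$. Embed $\Spec R$ into an affine space over $\Lambda$ and let $X$ be the normalization of its projective closure. The hyperplane at infinity pulls back to an ample effective Cartier divisor $H$ on $X$ with complement $\Spec \tilde{R}$. It is non-empty because $R$ is not finite over $\Lambda$. Let $Y$ be an irreducible component of $H$, with its reduced structure, and let $d \geq 1$ be its multiplicity in $H$. Then $\dim Y = \dim R - 1 \geq 2$.

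The regular loci of $X$ and $Y$ are open and contain the generic point of $Y$. Hence we can choose $p \in Y$ with $\dim \mathcal{O}_{Y,p} = 2$ such that $X$ and $Y$ are regular at $p$, and such that no component of $H$, $\operatorname{div}(c)$ or $\operatorname{div}(f)$ other than $Y$ contains $p$. Let $O = \mathcal{O}_{X,p}$, with maximal ideal $\mathfrak{m}$, and let $z$ be a local equation of $Y$. Then $O$ is regular of dimension $3$ and $z \notin \mathfrak{m}^2$. By the choice of $p$, we have $\tilde{R} \subset O[1/z]$, and both $c$ and $f$ are units in $O[1/z]$. Write $c = \varepsilon z^r$ with $\varepsilon \in O^{\times}$ and $r \in \mathbb{Z}$.

Let $\mathcal{I}$ be the ideal sheaf of the closure of $p$. Choose $N$ so large that $\mathcal{I}(NH)$ is generated by global sections and $\alpha = dN - r \geq 1$. The global sections of this sheaf belong to $\tilde{R}$, and its stalk at $p$ is $z^{-dN}\mathfrak{m}$. Hence there are $s_1,s_2 \in \tilde{R}$ such that $z$, $z^{dN}s_1$ and $z^{dN}s_2$ generate $\mathfrak{m}$. Put $u = \varepsilon z^{dN}s_1$ and $v = \varepsilon z^{dN}s_2$. Then $uz^{-\alpha} = cs_1$ and $vz^{-\alpha} = cs_2$ lie in $R$.
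\end{proof}

In the situation of the lemma, put $x = uz^{-\alpha}$ and $y = vz^{-\alpha}$. Theorem \ref{T:value} gives
\begin{equation}\label{E:family}
\rho(C(x^n,y)) = [(z,u^{2n},v)]\,[(z,u^n,v^2)]^{-1} \qquad (n \geq 1).
\end{equation}
All the ideals in (\ref{E:family}) are distinct, since $z,u,v$ is a regular system of parameters.

\begin{Thm}\label{T:dim3}
The conclusion of Theorem \ref{T:dim2} holds for every finitely generated algebra $R$ of dimension $\geq 3$ over $\mathbb{Z}$ or over a field.
\end{Thm}

\begin{proof}
Apply Lemma \ref{L:infinity} with $f=1$ to a quotient of $R$ which is a domain of dimension $\geq 3$, and compose $GL_2(R) \rightarrow GL_2(O[1/z])$ with $\rho$. By Proposition \ref{P:kernel}, the composite kills unipotent and diagonal matrices. Lifting $x$ and $y$ to $R$, we see that the image of $SL_2(R)$ contains all the elements (\ref{E:family}). Now use Lemma \ref{L:rank}.
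\end{proof}

A free group of infinite rank is not generated by finitely many conjugacy classes, because its abelianization is not finitely generated. Thus Theorem 2 follows from Theorems \ref{T:dim2} and \ref{T:dim3}. The freedom to invert $f$ in Lemma \ref{L:infinity} gives Theorem 3:

\begin{Thm}\label{T:Rap}
Let $R$ be a domain of dimension $\geq 3$ which is finitely generated over $\mathbb{Z}$, and let $K$ be its fraction field. Then no subgroup $\Gamma$ with $SL_2(R) \subset \Gamma \subset GL_2(K)$ is finitely generated.
\end{Thm}

\begin{proof}
If $\Gamma$ is finitely generated, then $\Gamma \subset GL_2(R[1/f])$ for some $f \neq 0$. Apply Lemma \ref{L:infinity} to this $f$. Then $\rho$ is defined on $\Gamma$, and the finitely generated group $\rho(\Gamma)$ contains all the elements (\ref{E:family}). This contradicts Lemma \ref{L:rank}.
\end{proof}

\subsection{Exponential automorphisms of the affine plane}

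Let $D$ be a domain containing $\mathbb{Q}$, with fraction field $K$. From now on, $x$ and $y$ are indeterminates. An automorphism of $D[x,y]$ is called exponential if it equals $\exp(\partial)$ for a locally nilpotent $D$-derivation $\partial$. The group $G = \Aut_D(D[x,y])$ acts on the tree of Section \ref{SS:Jung}.

Call a vertex integral if it can be written as $\langle 1,f \rangle$ with $D[f,g] = D[x,y]$ for some $g$. Its neighbours are the spaces $\langle 1,f,g+p(f) \rangle$, where $p \in K[T]$ is determined up to a polynomial of degree $\leq 1$. If some coefficient of $p$ in degree $\geq 2$ does not belong to $D$, we call the largest such degree the defect of the edge. Otherwise the edge has no defect.

\begin{Lem}\label{L:defect}
The existence and the value of the defect do not depend on the choice of $f$ and $g$.
\end{Lem}

\begin{proof}
Let $f',g'$ be another choice. Then $D[f'] = K[f] \cap D[x,y] = D[f]$, so $f' = af+b$ with $a \in D^{\times}$ and $b \in D$. From $D[f][g'] = D[f][g]$, we get $g' = cg + q(f)$ with $c \in D^{\times}$ and $q \in D[T]$. The polynomial $p'$ describing the same neighbour therefore satisfies $p'(aT+b) = cp(T) - q(T)$ up to terms of degree $\leq 1$. The degree of a polynomial with coefficients in the $D$-module $K/D$ is unchanged by multiplication by $c$ and by the substitution $T \mapsto aT+b$. The lemma follows.
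\end{proof}

Let $\FF$ be the free group on symbols $[2],[3],\dots$. An edge of defect $\delta$ receives the label $[\delta]$ when it is directed away from its integral vertex, and $[\delta]^{-1}$ in the opposite direction. All other edges receive the label $1$. By Lemma \ref{L:defect}, this labelling is well-defined and $G$-invariant. With the base vertex $\langle 1,x,y \rangle$, Lemma \ref{L:hom} gives a homomorphism $\sigma: G \rightarrow \FF$. We evaluate it on automorphisms of the kind studied by Edo and V\'en\'ereau in \cite{EV}.

\begin{Thm}\label{T:exp}
The homomorphism $\sigma$ kills all affine and all exponential automorphisms. If $D$ is not a field, its image is free of infinite rank. Hence $G$ is generated by affine and exponential automorphisms if and only if $D$ is a field.
\end{Thm}

\begin{proof}
Affine automorphisms fix the base vertex, and exponential automorphisms fix a vertex by Rentschler's theorem. So both are killed by $\sigma$. If $D$ is a field, they generate $G$ by the theorem of Jung and van der Kulk.

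Now let $z \in D$ be a non-zero non-unit and let $n \geq 3$. The compositional inverse of $P(T) = T + zT^2$ is the power series $\sum_{i \geq 1} c_{i-1}(-z)^{i-1}T^i$, where the $c_i$ are the Catalan numbers. Let $Q(T)$ be the sum of its first $n$ terms. Then $P(Q(T)) \equiv Q(P(T)) \equiv T$ modulo $z^n$. Hence
\[
x_1 = z^n x + P(y), \qquad y_1 = z^{-n}\big(y - Q(x_1)\big)
\]
belong to $D[x,y]$. Conversely, $y = z^n y_1 + Q(x_1)$ and $x = z^{-n}(x_1 - P(y))$ belong to $D[x_1,y_1]$. Thus $x \mapsto x_1$, $y \mapsto y_1$ defines an element $\varphi_n \in G$.

We compute $\sigma(\varphi_n)$ along the walk
\[
\langle 1,x,y \rangle, \quad \langle 1,y \rangle, \quad \langle 1,y,x_1 \rangle, \quad \langle 1,x_1 \rangle, \quad \langle 1,x_1,y_1 \rangle.
\]
The second and the fourth vertex are integral, and the first and the last edge have no defect. The middle vertex can be written in two ways:
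\[
\langle 1,\; y,\; x + z^{-n}P(y) \rangle = \langle 1,\; x_1,\; y_1 + z^{-n}Q(x_1) \rangle.
\]
The leading coefficient of $z^{-n}P$ is $z^{1-n} \notin D$, so the second edge has defect $2$. The leading coefficient of $z^{-n}Q$ is $\pm c_{n-1}z^{-1}$. It does not belong to $D$ because $c_{n-1}$ is a unit, so the third edge has defect $n$. Therefore
\[
\sigma(\varphi_n) = [2]\,[n]^{-1} \qquad (n \geq 3),
\]
and Lemma \ref{L:rank} completes the proof.
\end{proof}

\end{document}
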